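\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\e}{\varepsilon}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
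\newcommand{\Pin}{\mathrm{Pin}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\title{Wall-crossing for $G_2$-instantons on twisted products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Donaldson and Thomas proposed to define an invariant of $G_2$-manifolds by counting instantons. Donaldson and Segal later predicted that this count can jump, because instantons can bubble off in one-parameter families. Confirming this requires an example in which every instanton is known on both sides of a wall. We give such an example. It is a path of torsion-free $G_2$-structures on a closed 7-manifold with $b_1=0$, along which all instantons on a fixed $\SO(3)$-bundle are irreducible and regular, but their number changes by one. The instantons are identified with the fixed points of an anti-holomorphic involution on a moduli space of stable bundles, which we describe using elliptic pencils on K3 surfaces.
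\end{abstract}

\maketitle

\section{Introduction}

This article shows that the count of $G_2$-instantons is not a deformation invariant. Our example is a twisted product
$$Y=(S^1\times Z)/\sim,\qquad (\theta,x)\sim(-\theta,\tau(x)),$$
where $Z$ is a Calabi--Yau 3-fold and $\tau$ is a free anti-holomorphic involution. We first recall the counting problem, then state the result and outline its proof.

\subsection{Background}

The $G_2$-instanton equation is elliptic modulo gauge and has index zero. Donaldson and Thomas suggested counting its solutions to obtain an analogue of the Casson invariant \cite{DT}. The main obstacle is compactness, since Tian showed that instantons can concentrate along associative submanifolds \cite{Tian}. Donaldson and Segal argued that this should happen in codimension one, so that the count jumps across walls in the space of $G_2$-structures \cite{DS}. Their prediction is the starting point for the proposals to correct the count using Seiberg--Witten monopoles with multiple spinors \cite{Haydys,HW,DW}; see also \cite{Joyce}.

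The closest rigorous result is a gluing theorem of Walpuski, which produces a bubbling family of instantons from a Fueter section over an associative \cite{Wal17}. To conclude that a count changes, one must also control all the other instantons on the same bundle. The gluing constructions on closed $G_2$-manifolds, such as \cite{Wal13,SEW}, do not give this control. It is available for pulled back bundles on $S^1\times Z$, where instantons come from Hermitian Yang--Mills connections \cite{Wang}. Those moduli spaces can change when the K\"ahler class crosses a stability wall, but this is caused by reducible solutions. The degenerations of stable bundles which correspond to bubbling occur in complex codimension one, so a generic path misses them. To our knowledge, no closed example of the predicted jump has been given.

\subsection{A wall-crossing theorem}

Let $\M_Y(P,\phi)$ be the moduli space of $G_2$-instantons on a bundle $P$ for a $G_2$-structure $\phi$.

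\begin{theorem}\label{main}
There exist a closed 7-manifold $Y$ with $b_1(Y)=0$, an $\SO(3)$-bundle $P\to Y$, a smooth path $(\phi_t)_{|t|\leq t_0}$ of torsion-free $G_2$-structures and an integer $n\geq0$ with the following properties. For every $t$, the moduli space $\M_Y(P,\phi_t)$ is a finite set of irreducible, regular instantons, and
$$\#\M_Y(P,\phi_t)=\begin{cases}n+1&\text{if }t>0,\\ n&\text{if }t\leq0.\end{cases}$$
As $t$ decreases to $0$, the curvature of one of the $n+1$ instantons becomes unbounded.
\end{theorem}

Since the parity changes, no choice of signs makes the count invariant.

The strategy comes from Wilson's work on multi-monopoles \cite{Wilson}, which extends a programme of Salamon. On a mapping torus with small fibres, Wilson obtains solutions from fixed points of the monodromy acting on the moduli space of the fibre. Walls appear when the parameters of the fibre pass through the locus where that moduli space is non-compact. This locus has real codimension two, so the parameters must vary around the circle, and adiabatic analysis is needed. We instead use a manifold fibred over the interval $S^1/\pm1$, where the role of the monodromy is played by $\tau$. The parameters fixed by $\tau$ meet the non-compact locus in real codimension one. Constant parameters are therefore enough, and for these the correspondence with fixed points is exact.

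The proof has three parts. The first is Proposition \ref{classification}, which finds all the fixed points. Our $Z$ is fibred by K3 surfaces, and we take these fibres to be small. The fixed bundles are then Lazarsfeld--Mukai bundles \cite{Laz} of elliptic pencils on isolated fibres. Small fibre polarisations were used in a similar way by Friedman and Thomas \cite{Friedman,Thomas}.

The second is Proposition \ref{wall}, which constructs a wall where exactly one pencil acquires a fixed curve $R$. The corresponding bundle degenerates along $R$, and $(S^1\times R)/\sim$ is an associative $\R\PP^3\#\R\PP^3$ in $Y$.

The pencil exists on both sides of the wall, so no holomorphic bundle is lost. The third part, Proposition \ref{distinct}, shows that the resulting $\SO(3)$-bundles over $Y$ are nevertheless not isomorphic. They are distinguished by a secondary invariant in $\Z/8$, in the spirit of the Atiyah--Rees invariant \cite{AR}.

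\begin{remark}
Our metrics have restricted holonomy $\SU(3)$; they are ``barely $G_2$'' in the sense of \cite{HM}. We do not obtain an example with holonomy exactly $G_2$. We also make no claim about perturbations of $\phi_t$ with torsion, or about the proposed correction terms.
\end{remark}

\section{$G_2$-instantons on twisted products}

In this section we introduce our $G_2$-manifolds and reduce the instanton equation to a problem in complex geometry.

A connection $A$ on a $G_2$-manifold $(Y,\phi)$ is a \emph{$G_2$-instanton} if $F_A\wedge *\phi=0$. It is \emph{irreducible} if its stabiliser is trivial. It is \emph{regular} if the self-adjoint elliptic operator
\begin{equation}\label{linearisation}
(\xi,a)\mapsto\big(d_A^*a,\ d_A\xi+*(*\phi\wedge d_Aa)\big)
\end{equation}
is invertible.

Given an involution of a manifold, a complex vector bundle is \emph{Real} or \emph{quaternionic} if it is equipped with an anti-linear lift whose square is $+1$ or $-1$, respectively. A holomorphic line bundle on a compact connected complex manifold, invariant under an anti-holomorphic involution, is of exactly one of these types. On $\PP^1$ with the antipodal map, the Real line bundles are those of even degree.

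\subsection{A family of $G_2$-manifolds}

Identify $W=H^0((\PP^1)^3,\OO(2,2,2))$ with the Laurent polynomials in $x_1,x_2,x_3$ with exponents in $\{-1,0,1\}$. Define
$$r(x)=-x,\qquad \sigma(x_1,x_2,x_3)=(-1/\bar x_1,\ 1/\bar x_2,\ \bar x_3).$$
Let $W^\pm$ be the $\pm1$ eigenspaces of $r$. A subscript $\R$ denotes the polynomials with $q\circ\sigma=\bar q$. Our parameter space is
$$\mathcal{P}=W^-_\R\oplus W^+_\R\oplus W^-_\R.$$
A parameter $\p=(q_{-1},q_0,q_1)$ determines an anticanonical hypersurface $\tZ\subset(\PP^1)^4$ with equation
$$q(z):=z^{-1}q_{-1}+q_0+zq_1=0.$$
It is preserved by the commuting involutions
$$g(z,x)=(-z,r(x)),\qquad \tau(z,x)=(\bar z,\sigma(x)).$$
Both $\tau$ and $\tau g$ are free, because they are antipodal on the $x_1$-line and the $x_2$-line, respectively. Write $\pi:\tZ\to\PP^1$ for the projection to the $z$-line and $F_z$ for its fibres. Let $f,h_1,h_2,h_3$ be the pullbacks of $\OO(1)$ from the four factors.

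\begin{defn}
A parameter $\p$ is \emph{admissible} if $\tZ$ is smooth, $g$ acts freely on it, $F_0$ and $F_\infty$ are smooth, and every other fibre is smooth or has a single ordinary double point.
\end{defn}

This is an open condition, and we assume it from now on. By the Lefschetz theorem, $\tZ$ is simply connected and $\Pic\tZ$ has basis $f,h_1,h_2,h_3$. We call $F_z$ a \emph{real fibre} if $z\in\R\cup i\R\cup\{\infty\}$. It is then preserved by $\tau$ or $\tau g$. It is also smooth, because this involution is free and there is at most one singular point.

The residue of $d\log z\wedge d\log x_1\wedge d\log x_2\wedge d\log x_3/q(z)$ is a holomorphic volume form $\Omega$ with $g^*\Omega=\Omega$ and $\tau^*\Omega=\overline\Omega$. Set
$$H=f+h_1+h_2+h_3,\qquad \kappa=H+49f,$$
and let $\omega$ be the Ricci-flat K\"ahler form in the class $\kappa$. Uniqueness gives $g^*\omega=\omega$ and $\tau^*\omega=-\omega$. After scaling $\Omega$ by a positive constant,
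$$\phi=d\theta\wedge\omega+\re\Omega$$
is a torsion-free $G_2$-structure on the twisted product $Y$ of $Z=\tZ/g$. It depends smoothly on $\p$, and $b_1(Y)=0$. We write $X=Z/\tau$ for the hypersurface $\{\theta=0\}\subset Y$.

\begin{defn}\label{type}
A rank 2 bundle $\tE\to\tZ$ with trivial determinant has \emph{standard Chern class} if
$$c_2(\tE)\cdot(f,h_1,h_2,h_3)=(0,8,4,4).$$
An $\SO(3)$-bundle $P\to Y$ is \emph{standard} if its pullback to $S^1\times\tZ$ is the adjoint bundle of such an $\tE$, and $w_2(P)$ vanishes on the images in $X$ of the general real fibres.
\end{defn}

\subsection{A dimensional reduction}

Call a holomorphic bundle $\tE$ \emph{symmetric} if $g$ and $\tau$ lift to commuting involutions of $\PP(\tE)$, holomorphic and anti-holomorphic respectively. For stable bundles such lifts are unique, so the symmetric ones are the fixed points of $g$ and $\tau$ on the moduli space.

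A stable bundle has a unique Hermitian Yang--Mills connection \cite{UY}. If the bundle is symmetric, then $g$ and $\tau$ lift to its adjoint bundle and preserve this connection. (The lift of $\tau$ is obtained by composing with the fibrewise antipodal map of $\PP(\tE)$.) The connection therefore descends from $S^1\times\tZ$ to a $G_2$-instanton on an $\SO(3)$-bundle $P(\tE)\to Y$. The following converse is a variant of the reduction in \cite{Wang}.

\begin{prop}\label{reduction}
If $P$ is standard, this construction identifies $\M_Y(P,\phi)$ with the set of stable symmetric bundles $\tE$ with trivial determinant and $P(\tE)\simeq P$. All these instantons are irreducible. If $\tE$ is the pullback of $E\to Z$ and $H^1(Z,\End_0E)=0$, then the instanton is regular.
\end{prop}

\begin{proof}
Pull back an instanton to $S^1\times\tZ$ and write its curvature as $F=d\theta\wedge a+F'$. The instanton equation says that $F$ is a fixed non-zero multiple of $*(F\wedge\phi)$. Pairing this with $d\theta\wedge a$ shows that $\|a\|_{L^2}^2$ is a multiple of
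$$\int\operatorname{tr}(F\wedge F)\wedge\re\Omega.$$
This vanishes because $p_1(P)$ is pulled back from $\tZ$. In temporal gauge on $\R\times\tZ$, the instanton is thus the pullback of a Hermitian Yang--Mills connection. This lifts to a polystable bundle $\tE$ with standard Chern class, which is stable by Lemma \ref{stability} below.

As $\tZ$ is simply connected, the $\SO(3)$-connection has full holonomy and no non-trivial automorphisms. The deck transformations of $\R\times\tZ\to Y$ therefore have unique lifts preserving it. Hence $\tE$ is symmetric and determines the instanton, which is irreducible.

On $S^1\times Z$, the kernel of \eqref{linearisation} consists of $\theta$-independent sections. It is isomorphic to $H^0(\End_0E)\oplus H^1(\End_0E)$; see \cite{SEW}. The first summand vanishes by stability, and the kernel on $Y$ injects into the kernel on $S^1\times Z$.
\end{proof}

\section{The fixed point set}

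We now find all stable symmetric bundles which contribute to a standard $P$.

\subsection{Stability for small fibres}

\begin{lemma}\label{stability}
Let $\tE$ be holomorphic with standard Chern class. If it is $\kappa$-semistable, it is trivial on the general fibre. If it is trivial on the general fibre and $H^0(\tE)=0$, it is stable. If it is polystable, it is stable.
\end{lemma}

\begin{proof}
Let $L\subset\tE$ be a saturated rank one subsheaf, which is a line bundle. Put $\alpha=L\cdot H\cdot f$ and $\beta=L\cdot H^2$. The class $c_2(\tE)+L^2$ is effective, so $L^2\cdot H\geq-16$. Apply the Hodge index theorem to the form $(x,y)\mapsto x\cdot y\cdot H$, projecting $L$ to the span of $H$ and $f$. Since $f^2=0$ and $f\cdot H^2=12$, this gives $L^2\cdot H\leq\alpha\beta/6$. Therefore
$$\alpha\,(L\cdot\kappa^2)=\alpha(\beta+98\alpha)\geq98\alpha^2-96,$$
so $L\cdot\kappa^2$ has the same sign as $\alpha$ whenever $\alpha\neq0$.

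If $\tE$ were unstable on the general fibre, the relative Harder--Narasimhan filtration would give $L$ with $\alpha>0$. So a semistable $\tE$ restricts to a semistable bundle with $c_1=c_2=0$ on the general fibre. This restriction is self-dual with Euler characteristic $4$, so it has a section. The section vanishes nowhere, by semistability and $c_2=0$. The restriction is then trivial because $H^1(\OO)=0$.

Suppose $\tE$ is trivial on the general fibre. Then $\alpha\leq0$, and equality forces $L=kf$ for some $k\in\Z$. If $H^0(\tE)=0$ then $k<0$, which proves stability. Finally, if $\tE=L\oplus L^{-1}$ is polystable then $\alpha=0$, giving the contradiction $c_2=0$.
\end{proof}

\subsection{Bundles from elliptic pencils}

An \emph{elliptic pencil} on a K3 surface is a primitive, base point free line bundle $M$ with $M^2=0$. It has $h^0=2$ and no higher cohomology. The \emph{degree} of a class on a fibre is the triple of its intersection numbers with $h_1,h_2,h_3$.

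\begin{defn}
Let $\A(\p)$ be the set of pairs $(a,M)$, where $a\in\R_{>0}\cup i\R_{>0}$ and $M$ is a quaternionic elliptic pencil of degree $(4,2,2)$ on the real fibre $F_a$.
\end{defn}

The fibre $F_a$ embeds in $Z$. Let $S\subset Z$ be the reduced image of $F_0$, so the function $1-a^2/z^2$ has divisor $F_a-2S$. For $(a,M)\in\A(\p)$, define
$$G=\ker\big(H^0(M)\otimes\OO_Z\to M\big),\qquad E=G\otimes\OO_Z(S).$$
Then $E$ is a quaternionic rank 2 bundle, and this function gives a Real trivialisation of its determinant. Its pullback $\tE=\tE(a,M)$ is symmetric and fits into a sequence
\begin{equation}\label{LM}
0\to\tE(-f)\to\OO^2\to M\oplus g_*M\to0.
\end{equation}
This shows that $\tE$ has standard Chern class and $\pi_*\tE=\OO(-1)^2$. So it is stable by Lemma \ref{stability}. Away from $F_a\cup S$, the bundle $E$ is the product quaternionic bundle. Hence $P(\tE)$ is trivial over the general real fibres and is standard.

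\begin{prop}\label{classification}
If $\tE$ is stable and symmetric and $P(\tE)$ is standard, then $\tE\simeq\tE(a,M)$ for a unique $(a,M)\in\A(\p)$.
\end{prop}

\begin{proof}
By Lemma \ref{stability}, $V=\pi_*\tE$ has rank 2. The determinant of $\pi^*V\to\tE$ vanishes on a divisor $\sum n_zF_z$, with $\sum n_z=-\deg V$. Call $z$ \emph{special} if $n_z>0$. As $H^0(\tE)=0$, we have $\sum n_z\geq2$.

\smallskip
\noindent\emph{Step 1: a formula for $c_2$.}
Let $z$ be special. The map $V_z\to H^0(\tE|_{F_z})$ is injective, and $V_z\otimes\OO_{F_z}\to\tE|_{F_z}$ has generic rank one. Its image defines a pencil without fixed components
$$\varphi_z:F_z\dashrightarrow\PP(V_z),$$
whose Weil divisor class we denote by $M_z$. The kernel has class $-M_z$. Near $F_z$, filter $\tE$ by the subsheaves $\tE\cap\pi^*V(jF_z)$ for $0\leq j\leq n_z$. The successive quotients are torsion-free of rank one on $F_z$. The first is this kernel, and multiplication by an equation of $F_z$ embeds each in the previous one. Their classes are therefore $-M_{z,j}$, where $M_{z,1}=M_z$ and $M_{z,j}-M_z$ is effective. As $f^2=0$, computing Chern characters gives
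\begin{equation}\label{sum}
\sum_z\sum_{j=1}^{n_z}\deg M_{z,j}=(8,4,4).
\end{equation}

Every fibre is birational to a K3 surface, so a moving curve is not rational. Hence for $i=2,3$, either $M_z\cdot h_i\geq2$, or $M_z\cdot h_i=0$ and $\varphi_z$ factors through the $x_i$-line. The second case cannot hold for both values of $i$. A non-real special fibre would have an orbit of four fibres under $g$ and $\tau$, contradicting \eqref{sum}. So all special fibres are real.

\smallskip
\noindent\emph{Step 2: the real structures.}
Let $F_z$ be a general real fibre, with involution $\tau'\in\{\tau,\tau g\}$. Suppose $\tau'$ has a fixed point on $\PP(V_z)$. Then $P(\tE)$ restricts to $\underline{\R}\oplus\e\oplus\e$ on $F_z/\tau'$, where $\e$ is the line bundle of the double cover. Its second Stiefel--Whitney class is $w_1(\e)^2$, which is non-zero because $F_z$ is simply connected. This contradicts Definition \ref{type}. By continuity, $\tau'$ acts freely on $\PP(V_z)$ for every $z$ which it fixes.

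At $z=0,\infty$ this applies to both $\tau$ and $\tau g$. The antipodal map of $S^2$ composed with a half-turn has fixed points, so $g$ acts trivially on $\PP(V_0)$ and $\PP(V_\infty)$.

\smallskip
\noindent\emph{Step 3: there are exactly two terms in \eqref{sum}.}
Both $\tau$ and $\tau g$ have fixed points on the $x_3$-line. By Step 2, the equivariant map $\varphi_z$ cannot factor through this line, so $M_z\cdot h_3\geq2$ for all special $z$. In the same way, $M_z\cdot h_2\geq2$ if $z$ is fixed by $\tau$. Suppose $M_z\cdot h_2=0$. Then $z\neq0,\infty$, and $M_z,M_{-z}$ already exhaust the $h_3$-degree in \eqref{sum}. They are the only terms, so the total $h_2$-degree is zero, which is false.

Thus each term has degree at least $2$ against both $h_2$ and $h_3$. It follows that $\sum n_z=2$, that $M_z\cdot h_2=M_z\cdot h_3=2$, and that $V=\OO(-1)^2$.

\smallskip
\noindent\emph{Step 4: $0$ and $\infty$ are not special.}
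Suppose one of them is, and call it $z$. By Step 2 the map $\varphi_z$ is $g$-invariant, so $M_z$ descends to the Enriques surface $F_z/g$. Hence $M_z^2$ is a non-negative multiple of $4$. We have $M_z\cdot(h_2+h_3)=(h_2+h_3)^2=4$. By the Hodge index theorem, either $M_z=h_2+h_3$ or $M_z^2=0$.

The first case is impossible, since $h_2+h_3$ is Real for $\tau$ while $M_z$ is quaternionic by Step 2. In the second case $M_z$ is a multiple of an elliptic pencil. It is primitive, as a moving curve cannot have $h_2$-degree one. Then $\varphi_z$ descends to an elliptic fibration of $F_z/g$ without multiple fibres. But every elliptic fibration of an Enriques surface has two double fibres \cite[Chapter VIII]{BHPV}.

\smallskip
\noindent\emph{Step 5: conclusion.}
The special points are now $\pm a$ with $a\in\R_{>0}\cup i\R_{>0}$, and $n_{\pm a}=1$. The determinant of $\pi^*V\to\tE$ vanishes to first order along the smooth surface $F_a$. This map therefore has rank one at every point of $F_a$, so $M=M_a$ is base point free. As in Step 4 it is an elliptic pencil. It is quaternionic by Step 2 and has degree $(4,2,2)$ by \eqref{sum}.

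The action of $g$ on $\PP(V)=\PP^1\times\PP^1$ is trivial on the second factor, since it is trivial over $z=0$. Hence $\tE$ is given by \eqref{LM}. The pair $(a,M)$ was recovered from $\tE$, so it is unique.
\end{proof}

\subsection{Regularity}

Suppose $q\in W$ defines a smooth K3 surface $F$. Near $q$, choose a marking and the residue 2-form. Each $x\in H^2(F;\Z)$ then has a holomorphic \emph{period} $p_x$, which vanishes exactly where $x$ is algebraic.

\begin{lemma}\label{regular}
If $z\mapsto p_M(q(z))$ has a simple zero at $a$, then the instanton determined by $(a,M)\in\A(\p)$ is regular.
\end{lemma}

\begin{proof}
Regard $M$ as a sheaf on $Z$. Its cohomology lies in degree zero, so $G[1]$ is its image under the spherical twist by $\OO_Z$. This is an equivalence \cite{ST}, and hence $\Ext^1(G,G)\simeq\Ext^1_Z(M,M)$. A first order deformation of the sheaf $M$ is a line bundle on a first order deformation of $F_a$ in $Z$. We have $H^1(\OO_{F_a})=0$, and the only infinitesimal motion of $F_a$ is $\partial_z$. By hypothesis $M$ does not extend in this direction. Thus $H^1(\End E)=0$, and Proposition \ref{reduction} applies.
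\end{proof}

\section{Transversality and the wall}

This section constructs a parameter at which exactly one element of $\A(\p)$ degenerates. We first find a suitable fibre, and then place it in a sufficiently general 3-fold.

\subsection{Families of pencils}

Let $N$ be the lattice spanned by $h_1,h_2,h_3$ on a smooth surface $F$ of type $(2,2,2)$.

\begin{lemma}\label{periods}
The map $x\mapsto dp_x$ from $(\Pic F/N)\otimes\C$ to $W^*$ is injective.
\end{lemma}

\begin{proof}
Let $T$ be the tangent bundle of $(\PP^1)^3$. The cokernel of the Kodaira--Spencer map $W\to H^1(T_F)$ embeds in $H^1(T|_F)\simeq\C^3$. The image lies in the 17-dimensional annihilator of $N$, so it equals this annihilator. Finally, $dp_x$ is the pairing of the Kodaira--Spencer map with $x$.
\end{proof}

So the locus where $k$ classes, independent modulo $N$, remain algebraic is a submanifold of codimension $k$. If their span with $N$ is preserved by a real structure, the real part of this locus has real codimension $k$.

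\begin{lemma}\label{fixedcurve}
Let $D$ be an elliptic pencil on $F$, and let $R$ be a smooth rational curve with $D\cdot R=1$. On a nearby surface where $D+R$ is algebraic, it has $h^0=2$ and $h^1=0$. It is an elliptic pencil there if and only if $R$ is not algebraic.
\end{lemma}

\begin{proof}
We have $(D+R)^2=0$ and $(D+R)\cdot R=-1$. So $D+R$ is primitive and $|D+R|=|D|+R$ on $F$. Riemann--Roch gives $h^1=0$, so the sections deform. If surfaces converging to $F$ have fixed curves, these converge into the fixed part $R$ and eventually have class $R$. Without fixed curves, a linear system of square zero is base point free. Conversely, if the class $R$ is algebraic then it is effective, and $D+R$ is not nef.
\end{proof}

\subsection{A K3 surface on the wall}

\begin{lemma}\label{K3}
There is $q^*\in W_\R$ whose surface $F$ is smooth and has the following properties.
\begin{enumerate}
\item It contains a $\sigma$-invariant line $R$ of degree $(1,0,0)$, and a $\sigma$-invariant elliptic pencil $M_0$ of degree $(3,2,2)$ with $M_0\cdot R=1$.
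\item Setting $M=M_0+R$, the classes $h_1,h_2,h_3,M,R$ form a basis of $\Pic F\otimes\Q$.
\item The covectors $dp_M$ and $dp_R$ remain independent when restricted to $W^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add a fourth factor $\PP^1$ with coordinate $y$ and the antipodal real structure. Then $\OO(1,1,1,1)$ is Real. Fix general real points $u,u'$ of the $(x_2,x_3)$-quadric. Let $\ell,\ell'$ be general real sections vanishing identically over $u,u'$, respectively.

The surface $F'=\{\ell=\ell'=0\}$ meets the fibres over $u,u'$ in smooth $(1,1)$-curves $R,R'$. It is smooth away from these by Bertini's theorem. It is smooth along $R$, because the two derivatives of $\ell$ normal to that fibre are general $(1,1)$-forms and have no common zero on $R$. The same holds for $R'$. Containing a $y$-line imposes four conditions on $(x_1,x_2,x_3)$, so $F'$ contains none. Forgetting $y$ therefore embeds $F'$ as a smooth real surface of type $(2,2,2)$.

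Projection to the $y$-line is an elliptic pencil $D$ of degree $(2,2,2)$. The curves $R,R'$ are disjoint lines of degree $(1,0,0)$, with $D\cdot R=D\cdot R'=1$. The Gram determinant of $h_1,h_2,h_3,D,R,R'$ is $\pm128$, so these classes are independent. Move to a very general nearby real point of the locus where $M_0=D+R'$ and $R$ stay algebraic. Then (2) holds by Lemma \ref{periods}, and (1) by Lemma \ref{fixedcurve}.

For (3), let $\Lambda\subset W_\R^*$ be the conormal plane of $\{p_M=p_R=0\}\cap W_\R$. We need $\Lambda$ to contain no non-zero $r$-invariant covector. Let $\mathcal{G}$ be the identity component of the group of automorphisms of $(\PP^1)^3$ commuting with $\sigma$. We claim that for each $\lambda\neq0$, the set of $\gamma\in\mathcal{G}$ for which $\gamma\lambda$ is $r$-invariant has codimension at least two. As $\PP(\Lambda)$ is one-dimensional, (3) then holds after moving $F$ by a general $\gamma$.

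Write the Lie algebra as $\bigoplus_{i=1}^3(\mathfrak{k}_i\oplus\mathfrak{m}_i)$, where $r$ acts by $+1$ on the lines $\mathfrak{k}_i$ and by $-1$ on the planes $\mathfrak{m}_i$. It suffices to show that $\mathfrak{m}\lambda$ has dimension at least two for every $r$-invariant $\lambda\neq0$, where $\mathfrak{m}=\bigoplus\mathfrak{m}_i$. Otherwise the stabiliser $\mathfrak{a}$ of $\lambda$ contains a hyperplane in $\mathfrak{m}$. It contains no $\mathfrak{m}_i$, because $\mathfrak{m}_i$ generates a simple factor and this has no invariant vectors in $W^*$. So there are a basis $A,B$ of $\mathfrak{m}_1$ and an element $B'\in\mathfrak{m}_2$ with $A,B+B'\in\mathfrak{a}$. Their bracket $K=[A,B]$ spans $\mathfrak{k}_1$. Then $\mathfrak{a}$ contains $[K,A]$ and $[K,B]$, which span $\mathfrak{m}_1$. This is a contradiction.
\end{proof}

The class $M$ has degree $(4,2,2)$. It is quaternionic because $M\cdot R=-1$ is odd.

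\begin{lemma}\label{lattice}
On any such $F$, the only algebraic classes of square zero and degree $(4,2,2)$ are $M$ and $M'=2(h_2+h_3)-M$. The class $M'$ is an elliptic pencil.
\end{lemma}

\begin{proof}
The projections of $M$ and $R$ to $N^\perp$ are
$$\mu=M-h_2-h_3,\qquad\rho=R-\tfrac14(h_2+h_3-h_1).$$
They satisfy $\mu^2=-4$, $\rho^2=-7/4$ and $\mu\cdot\rho=-1$. For $\xi$ in their span, put $i=-\xi\cdot\mu$ and $j=-\xi\cdot\rho$. Inverting the Gram matrix gives
\begin{equation}\label{norm}
-24\,\xi^2=6i^2+(4j-i)^2.
\end{equation}
A class as in the statement has the form $h_2+h_3+\xi$, with $\xi^2=-4$ and $i,j\in\Z$. The only solutions of \eqref{norm} are then $(i,j)=\pm(4,1)$, so $\xi=\pm\mu$.

A second line of degree $(1,0,0)$ would be disjoint from $R$. Its projection would have $\xi^2=-7/4$, $j=-1/4$ and $i\in\Z$. But $6i^2+(i+1)^2=42$ has no integer solution. So $R$ is the only curve contracted by the degree two map $(x_2,x_3):F\to\PP^1\times\PP^1$. Let $\iota$ be the covering involution. Pushing a general member of $|M_0|$ forward and pulling it back gives
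$$2(h_2+h_3)=M_0+\iota^*M_0+kR.$$
Intersecting with $R$ shows that $k=1$. Hence $M'=\iota^*M_0$ is an elliptic pencil.
\end{proof}

\subsection{A general point of the wall}

Let $\mathcal{S}$ be a small neighbourhood of $q^*$ in $\{p_M=p_R=0\}\cap W_\R$, and define
$$\mathcal{W}=\{\p\in\mathcal{P}:q(1)\in\mathcal{S}\}.$$

\begin{lemma}\label{generic}
Almost every $\p\in\mathcal{W}$ is admissible and has the following properties.
\begin{enumerate}
\item $F_1$ has Picard rank 5, and $p_M(q(z))$ and $p_R(q(z))$ have simple zeros at $z=1$.
\item A real fibre $F_z$ with $z\neq0,\pm1,\infty$ has Picard rank at most 4. The period of any algebraic class outside $N_\Q$ has a simple zero at $z$.
\item If $x\notin N_\Q$ is algebraic on $F_0$ or $F_\infty$, its period has a simple zero there. It remains algebraic on this fibre for all nearby parameters.
\end{enumerate}
\end{lemma}

\begin{proof}
Use $q(1)=q^++q^-\in\mathcal{S}$ and $q_1\in W_\R^-$ as coordinates on $\mathcal{W}$, so that
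\begin{equation}\label{evaluation}
q(z)=q^++z^{-1}q^-+(z-z^{-1})q_1.
\end{equation}
By Lemma \ref{K3}(3), the map $q^+:\mathcal{S}\to W_\R^+$ is a submersion.

The polynomials whose surface is neither smooth nor one-nodal form a set of complex codimension at least two, as in the construction of Lefschetz pencils. For general $q^+$, this set meets $q^++W^-$ in codimension at least two. By \eqref{evaluation}, the fibres avoid it for general $q_1$. The linear system $W^-$ is base point free, and $F_{\pm1}$ are smooth. So for general $q_1$, Bertini's theorem shows that $\tZ,F_0,F_\infty$ are smooth, and $\tZ$ misses the sixteen fixed points of $g$. This proves admissibility.

The rank in (1) follows from Lemma \ref{periods}. The simple zeros follow from Lemma \ref{K3}(3), since $q'(1)=2q_1-q^-$.

For real $z\neq0,\pm1$, equation \eqref{evaluation} defines a submersion $\mathcal{W}\to W_\R$. For imaginary $z\neq0$, it defines a submersion to $W^+_\R\oplus iW^-_\R$, which is the real subspace for $\sigma r$. By parametric transversality, for almost every $\p$ the two real circles are transverse to each of the countably many real loci given by Lemma \ref{periods}. This is (2).

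Near $z=0$ the fibres are defined by $q_{-1}+zq_0+z^2q_1$, and $(q_{-1},q_0)$ is a submersion on $\mathcal{W}$. Locally on $W^-_\R$, each period $p_x$ is either non-zero almost everywhere or identically zero. In the second case it vanishes on $W^-$, so $dp_x$ is non-zero on $W^+$ by Lemma \ref{periods}. Then $dp_x(q_0)\neq0$ for almost every $q_0$. The argument at $\infty$ is the same.
\end{proof}

Fix such a parameter $\p_0$. For nearby $\p$, the periods of $M$ and $R$ have unique zeros $a_M,a_R$ near $1$, and these are real. By Lemma \ref{periods}, we can choose an affine path $\p_t$ through $\p_0$ along which $a_M-a_R$ has a simple zero at $t=0$.

\begin{prop}\label{wall}
For small $t$, the set $\A(\p_t)$ consists of finitely many pairs varying smoothly through $t=0$, together with the pair $(a_M,M)$ if $t\neq0$. All the corresponding instantons are regular.
\end{prop}

\begin{proof}
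Consider the algebraic classes of square zero and degree $(4,2,2)$ on real fibres. None lies in $N_\Q$, whose only element of this degree is $h_2+h_3$. The real fibres form a compact family of smooth surfaces, and the Hodge index theorem bounds these classes. So for small $t$, each is a continuation of such a class for $\p_0$. By Lemma \ref{generic}, there are finitely many of the latter, and each has a simple period zero and thus a unique continuation.

The classes on $F_0$ and $F_\infty$ stay on those fibres and do not contribute to $\A(\p_t)$. A class on a fibre as in Lemma \ref{generic}(2) stays on a real fibre, by uniqueness of the zero of its period. If it is an elliptic pencil for $t=0$, it remains one. If it is not nef, then it meets some $(-2)$-curve negatively. That curve lies in the same rank 4 lattice, so its class stays effective and the given class stays non-nef. Primitivity and being quaternionic are also locally constant conditions.

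On $F_1$ there are only $M$ and $M'$, by Lemma \ref{lattice}. The class $M'$ is an elliptic pencil for all small $t$. By Lemma \ref{fixedcurve}, $M$ is one exactly when $a_M\neq a_R$, that is, when $t\neq0$. Regularity follows from Lemma \ref{regular}.
\end{proof}

\section{The topology of the bundles}

For small real $t\neq0$, let $E_t\to Z$ be the bundle determined by $(a_M,M)$, and let $\tE_t$ be its pullback. Identify the manifolds for different $t$ by a smooth equivariant trivialisation. Then $P(\tE_t)$ has a constant isomorphism type $P_+$ for $t>0$ and $P_-$ for $t<0$. We show that these are different.

\subsection{An invariant in $\Z/8$}

The one-sided hypersurface $X$ in the spin manifold $Y$ inherits a $\Pin^-$ structure. Pull this back to $\tX=\tZ/\tau$. Let $\e$ be the real line bundle of the double cover defined by $\tau$, which is also the orientation bundle.

Let $E$ be a quaternionic rank 2 bundle with a Real trivialisation of its determinant. A compatible Hermitian metric gives an anti-linear map $J$ of the fibres with $J^2=-1$. Composing $J$ with the lift of $\tau$ gives a linear involution, so $E$ descends to an $\SU(2)$-bundle on the quotient by $\tau$. One example is $E_L=L\oplus L^{-1}$ for a quaternionic line bundle $L$. The rank 4 real bundle
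$$\Hom_{\HH}(E_L,E)=E\otimes L$$
descends to the quotient, and it has a spin structure there with spinor bundles $E_L$ and $E$.

\begin{lemma}\label{sign}
Negating the trivialisation of $\det E$ replaces the descended $\SU(2)$-bundle by its tensor product with $\e$. It leaves the Real bundle $E\otimes L$ unchanged and twists its spin structure by $\e$.
\end{lemma}

\begin{proof}
The first statement holds because $J$ is negated. For the second, multiply by $i$ on $E$ and by $-i$ on $L$. This acts trivially on $E\otimes L$, negates the trivialisation of $\det E$, and negates both anti-linear lifts of $\tau$. Negating both lifts tensors both spinor bundles with $\e$.
\end{proof}

The zero set of a transverse section of $\Hom_{\HH}(E_L,E)$ is a surface with an induced $\Pin^-$ structure. We use the following facts from \cite{KT}. The bordism group $\Omega_2^{\Pin^-}$ is $\Z/8$, and the class of a surface reduces modulo 2 to its Euler characteristic. Twisting the structure by the orientation bundle negates the class. The two structures on $\R\PP^2$ represent $\pm1$.

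\begin{defn}
For an $\SU(2)$-bundle $E\to\tX$, let $\beta(E)\in\Z/8$ be the class of this zero set, taking $L=h_1+f$.
\end{defn}

This is independent of the section. Lemma \ref{sign} gives $\beta(E\otimes\e)=-\beta(E)$. Since $\pi_1(\tX)=\Z/2$, the only lifts of the adjoint bundle of $E$ are $E$ and $E\otimes\e$. Hence the set $\{\pm\beta(E)\}$ is an invariant of the adjoint bundle.

\subsection{Computing the invariant}

\begin{lemma}\label{even}
For $t\neq0$, we have $\beta(\tE_t)\in\{0,4\}$.
\end{lemma}

\begin{proof}
Write $a=a_M$. By \eqref{LM}, multiplication by $z^2-a^2$ gives a map $\OO(-f)^2\to\tE_t$. The Real maps $s:\OO(-h_1)\to\OO^2$ form a copy of $\HH$, and the non-zero ones vanish nowhere. Composing gives a Real section of $\tE_t\otimes L$.

This section vanishes only on $F_a\cup F_{-a}$. On $F_a$ it vanishes where the image of $s$ is the kernel of $\OO^2\to M$, which is a curve $\Gamma_a\in|h_1+M|$. There is a similar curve $\Gamma_{-a}\subset F_{-a}$. For general $s$ these curves are smooth by Bertini's theorem. The section is then transverse, since $\OO(-f)^2\to\tE_t$ is locally $\operatorname{diag}(z\mp a,1)$. We have $(h_1+M)^2=8$, so $\Gamma_a/\tau$ has Euler characteristic $-4$. Its class $\beta_a\in\Z/8$ is therefore even.

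The classes $\beta_a$ and $\beta_{-a}$ are separately independent of $s$, because $\HH\setminus0$ is connected and the zeros stay in their respective fibres. The involution $g$ preserves the $\Pin^-$ structure. It lifts to $\tE_t$ and to $L$, compatibly with their quaternionic structures and with $\det\tE_t$. These lifts permute the sections above and exchange $F_a$ with $F_{-a}$. Thus $\beta_{-a}=\beta_a$ and $\beta(\tE_t)=2\beta_a$.
\end{proof}

\begin{lemma}\label{jump}
For small $t>0$, we have $\beta(\tE_t)-\beta(\tE_{-t})=4$.
\end{lemma}

\begin{proof}
We first describe the degeneration near $R$. Allow $t$ to be complex, and let $\mathcal{Z}$ be the total space of the 3-folds $Z$. The fibres $F_{a_M}$ sweep out a smooth hypersurface $\mathcal{F}\subset\mathcal{Z}$ with equation $\zeta=z-a_M(t)$. The class $M$ gives a quaternionic line bundle on $\mathcal{F}$. By Lemma \ref{fixedcurve}, its fibrewise sections give an equivariant map $s:\OO^2\to M$, which vanishes only along the curve $R$ over $t=0$.

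We claim that $s$ vanishes transversely. The period of $R$ has a simple zero along $\mathcal{F}$, so $R$ does not deform to first order. Its normal bundle in $\mathcal{F}$ is thus the non-split extension of $\OO$ by $\OO(-2)$, namely $\OO(-1)^2$. As $M|_R=\OO(-1)$, the derivative $ds:\OO(-1)^2\to\OO(-1)^2$ is a constant matrix. On the subbundle $\OO(-2)$ it is given by the two sections of $M_0$, so it vanishes nowhere there. A constant matrix of rank less than two would vanish on this subbundle at some point. This proves the claim.

Extend $M$ and $s$ smoothly to a neighbourhood of $\mathcal{F}$, using an equivariant retraction whose derivative is complex linear along $\mathcal{F}$. For real $t\neq0$, the kernel of
$$b=(s,\zeta):\C^2\oplus M\to M$$
is smoothly and equivariantly isomorphic to $E_t$ near $F_{a_M}$. Indeed, both map to $\C^2$ with determinant $\zeta$ and the same image along this fibre, and these data determine the smooth type of an elementary modification. Since $E_t$ is self-dual, we obtain
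$$E_t\otimes M\simeq B/\C b,\qquad B=\Hom(\C^2\oplus M,M).$$
Here $b$ is a Real section of the rank 3 bundle $B$, vanishing transversely along $R\subset\mathcal{Z}$.

Let $\mathcal{N}$ be the normal bundle of $R$ in $Z$. The derivative of $b$ and a Real splitting identify $B$ with $\mathcal{N}\oplus\C$. In tubular coordinates $(\nu,t)$, we can deform $b$ to its linear part without creating zeros. On a tubular neighbourhood $U\subset Z$ of $R$, this gives
\begin{equation}\label{model}
E_t\otimes M\simeq(\mathcal{N}\oplus\C)/\C(\nu,t).
\end{equation}
The trivialisation of $\det E_t$ comes from a fixed isomorphism $\det B\simeq M^2$, by taking the wedge product with $(\nu,t)$. Outside the interior of $U$, the bundles $E_t$ and all these identifications extend continuously over $t=0$.

Consider the Real section $[(0,1)]$ of \eqref{model}. It has no zeros on $\partial U$, even for $t=0$. For $t\neq0$ it vanishes exactly on $R$. There \eqref{model} is identified with $\mathcal{N}$, and the derivative of the section is $-t^{-1}\mathrm{id}$. Multiplication by a non-zero real scalar preserves a spin structure on a rank 4 bundle. However, the trivialisation of $\det E_t$ along $R$ is $t$ times a fixed one. By Lemma \ref{sign}, the spin structures on $\mathcal{N}/\tau$ for $t>0$ and $t<0$ differ by $\e$. So the zero set $R/\tau=\R\PP^2$ receives opposite $\Pin^-$ structures, and its class changes by $\pm2$.

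Now pass to $\tX$. The preimage of $U/\tau$ consists of two copies of it, on which $\tE_t$ and the $\Pin^-$ structure are pulled back. Each copy retracts to a surface, so the $\SU(2)$-bundles $E_L$ and $E_M$ are isomorphic over it. We may therefore use the section above on both copies. Extend it over the rest of $\tX$, transversely and continuously in $t$. The other components of the zero set contribute the same class for both signs of $t$. The two projective planes contribute equal changes, so the total is $\pm4=4\in\Z/8$.
\end{proof}

\begin{prop}\label{distinct}
The $\SO(3)$-bundles $P_+$ and $P_-$ are not isomorphic.
\end{prop}

\begin{proof}
Their pullbacks to $\tX$ are the adjoint bundles of $\tE_t$ and $\tE_{-t}$ for $t>0$. By Lemmas \ref{even} and \ref{jump}, the invariant $\{\pm\beta\}$ is $\{0\}$ for one and $\{4\}$ for the other.
\end{proof}

\section{Counting $G_2$-instantons}

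\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi_t$ be the $G_2$-structure determined by $\p_t$, and take $P=P_+$. This bundle is standard. By Propositions \ref{reduction} and \ref{classification}, every instanton on $P$ is irreducible and
$$\M_Y(P,\phi_t)\simeq\{(a,M)\in\A(\p_t):P(\tE(a,M))\simeq P\}.$$
By Proposition \ref{wall}, this set is finite and all its points are regular when $t$ is small. Each pair which varies smoothly through $t=0$ determines an $\SO(3)$-bundle of constant isomorphism type. Let $n$ be the number of these pairs for which it is $P$. The only other pair is $(a_M,M)$, which exists for $t\neq0$. By Proposition \ref{distinct}, it contributes exactly when $t>0$. This gives the stated counts.

By the implicit function theorem, the $n$ instantons for $\phi_0$ extend to locally unique families for small $t$. Suppose the remaining instanton had uniformly bounded curvature along a sequence $t\to0^+$. By Uhlenbeck compactness and elliptic regularity, a subsequence would converge modulo gauge to a point of $\M_Y(P,\phi_0)$. This contradicts local uniqueness.
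\end{proof}

\begin{remark}
The same argument applies on a neighbourhood of $\p_0$ in $\mathcal{P}$. The hypersurface $\{a_M=a_R\}$ divides it into two chambers, with counts $n+1$ and $n$. On the wall, the kernel of $\OO^2\to M$ is the bundle of the smaller pencil $M_0$, which is stable by the proof of Lemma \ref{stability}. So at the level of holomorphic bundles, the lost instanton degenerates along $R$ to another irreducible solution, as in the picture of \cite{DS}.
\end{remark}

\begin{thebibliography}{BHPV04}

\bibitem[AR76]{AR} M. F. Atiyah and E. Rees, \emph{Vector bundles on projective 3-space}, Invent. Math. 35 (1976), 131--153.

\bibitem[BHPV04]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, second edition, Springer, 2004.

\bibitem[DW19]{DW} A. Doan and T. Walpuski, \emph{On counting associative submanifolds and Seiberg--Witten monopoles}, Pure Appl. Math. Q. 15 (2019), 1047--1133.

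\bibitem[DS11]{DS} S. Donaldson and E. Segal, \emph{Gauge theory in higher dimensions, II}, Surveys in Differential Geometry XVI, International Press, 2011, 1--41.

\bibitem[DT98]{DT} S. Donaldson and R. Thomas, \emph{Gauge theory in higher dimensions}, in The Geometric Universe, Oxford University Press, 1998, 31--47.

\bibitem[Fri98]{Friedman} R. Friedman, \emph{Algebraic surfaces and holomorphic vector bundles}, Springer, 1998.

\bibitem[HM99]{HM} J. Harvey and G. Moore, \emph{Superpotentials and membrane instantons}, arXiv:hep-th/9907026.

\bibitem[Hay12]{Haydys} A. Haydys, \emph{Gauge theory, calibrated geometry and harmonic spinors}, J. Lond. Math. Soc. 86 (2012), 482--498.

\bibitem[HW15]{HW} A. Haydys and T. Walpuski, \emph{A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. 25 (2015), 1799--1821.

\bibitem[Joy16]{Joyce} D. Joyce, \emph{Conjectures on counting associative 3-folds in $G_2$-manifolds}, arXiv:1610.09836.

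\bibitem[KT90]{KT} R. Kirby and L. Taylor, \emph{Pin structures on low-dimensional manifolds}, in Geometry of Low-Dimensional Manifolds 2, Cambridge University Press, 1990, 177--242.

\bibitem[Laz86]{Laz} R. Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. 23 (1986), 299--307.

\bibitem[SW15]{SEW} H. S\'a Earp and T. Walpuski, \emph{$G_2$-instantons over twisted connected sums}, Geom. Topol. 19 (2015), 1263--1285.

\bibitem[ST01]{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001), 37--108.

\bibitem[Tho00]{Thomas} R. Thomas, \emph{A holomorphic Casson invariant for Calabi--Yau 3-folds, and bundles on K3 fibrations}, J. Differential Geom. 54 (2000), 367--438.

\bibitem[Tia00]{Tian} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000), 193--268.

\bibitem[UY86]{UY} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986), S257--S293.

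\bibitem[Wal13]{Wal13} T. Walpuski, \emph{$G_2$-instantons on generalised Kummer constructions}, Geom. Topol. 17 (2013), 2345--2388.

\bibitem[Wal17]{Wal17} T. Walpuski, \emph{$G_2$-instantons, associative submanifolds and Fueter sections}, Comm. Anal. Geom. 25 (2017), 847--893.

\bibitem[Wan20]{Wang} Y. Wang, \emph{Moduli spaces of $G_2$ and $\mathrm{Spin}(7)$-instantons on product manifolds}, Ann. Henri Poincar\'e 21 (2020).

\bibitem[Wil26]{Wilson} B. Wilson, \emph{Existence of multi-monopoles on mapping tori}, arXiv:2605.22574.

\end{thebibliography}

\end{document}
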